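\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\bG}{\mathbf\Gamma}
\newcommand{\h}{\mathsf h}
\newcommand{\g}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\newcommand{\lle}{\preccurlyeq}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ord}{ord}
\allowdisplaybreaks

\begin{document}
\title{The fourth moment of dihedral Artin $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an asymptotic formula with a power saving for the fourth moment of the central values of odd dihedral Artin $L$-functions, ordered by conductor. It agrees with the prediction of Conrey, Farmer, Keating, Rubinstein and Snaith. For class group $L$-functions, averaged over the discriminant, it gives the predicted fourth moment as an upper bound. Earlier asymptotic formulae stop at the second moment, which is due to Duke, Friedlander and Iwaniec. The proof passes to a dual family of Dirichlet characters of square modulus.
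\end{abstract}

\maketitle

\section{Introduction}

Moments of central values are a standard test of how well a family of $L$-functions is understood. Keating and Snaith \cite{KS} and Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} have predicted all of them, but in the classical families only the first few are known. For symplectic families the fourth moment is already hard. In the case of quadratic Dirichlet $L$-functions it was evaluated unconditionally only recently, by Shen and Stucky \cite{SS}, with an error term that saves a power of the logarithm.

This paper concerns the symplectic family attached to class group characters, and more generally ring class characters, of imaginary quadratic fields. There are about $d^{1/2}$ such $L$-functions of conductor $d$. Their second moment was evaluated by Duke, Friedlander and Iwaniec \cite{DFI2}. That result was applied to non-vanishing by Blomer \cite{Bl}, refined by Templier \cite{Te} and extended to number fields by Yang \cite{Ya}. Fouvry and Iwaniec \cite{FI} averaged over the discriminant as well, and found symplectic statistics for the low-lying zeros under the Riemann hypothesis.

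The fourth moment over all conductors $d\le X$ should have size $X^{3/2}(\log X)^{10}$. Orthogonality of characters bounds it by $X^{2+\epsilon}$. Combining the second moment with subconvexity \cite{DFI3,BHM} saves a small power, but even the Weyl bound would give only $X^{11/6+\epsilon}$ in this way. We know of no earlier bound of Lindel\"of strength for this moment. Here we prove the full conjectured asymptotic formula.

To state the results, let $d\equiv0,3\pmod 4$ be a positive integer and write $d=d_0f^2$, where $-d_0$ is a fundamental discriminant. Let $\cO_d$ be the quadratic order of discriminant $-d$, let $\cC_d$ be its class group, of order $h(d)$, and put $\chi_d=(\frac{-d}{\cdot})$. For a character $\psi$ of $\cC_d$, let $c_\psi$ be the largest $c\mid f$ such that $\psi$ factors through $\cC_{d/c^2}$. We call $\psi$ primitive if $c_\psi=1$, and a star on a sum restricts it to primitive characters. In all cases $L(s,\psi)$ is the $L$-function of the primitive Hecke character attached to $\psi$. Its Dirichlet coefficients are real. The known second moment reads as follows.

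\begin{thm}[Duke, Friedlander and Iwaniec]
There are constants $c_{jk}$ and $\delta>0$ such that, for fundamental discriminants $-d$,
\[
\frac1{h(d)}\sum_{\psi}L(\tfrac12,\psi)^2=\sum_{j+k\le3}c_{jk}L^{(j)}(1,\chi_d)(\log d)^k+O(d^{-\delta}).
\]
\end{thm}

Let $\mathcal F(X)$ be the set of isomorphism classes of odd, self-dual, irreducible two-dimensional Artin representations of $\mathbb Q$ of conductor at most $X$. These are the odd representations with dihedral image, and they correspond to the newforms of weight one with real coefficients. Induction is a two-to-one map from the primitive characters of $\cC_d$ with $\psi^2\ne1$ onto the representations of this kind with conductor $d$. Our main result is the following.

\begin{thm}\label{thm:main}
There are $\delta>0$ and a polynomial $P_{10}$ of degree $10$ such that
\[
\sum_{\varrho\in\mathcal F(X)}L(\tfrac12,\varrho)^4=X^{3/2}P_{10}(\log X)+O(X^{3/2-\delta}).
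\]
The leading coefficient of $P_{10}$ is $A_1(0)/(29030400\,\pi)$, with $A_D$ as in \eqref{eq:A}.
\end{thm}

We deduce this from a formula with shifts. For $\alpha\in\mathbb C^4$ put $\langle\alpha\rangle=\frac12\sum\alpha_i$, $\beta(\alpha)=\frac32+\langle\alpha\rangle$ and
\begin{gather*}
\cL(\alpha,\psi)=\prod_{i}L(\tfrac12+\alpha_i,\psi),\qquad
\bG(\alpha)=\prod_i(2\pi)^{-\alpha_i}\Gamma(\tfrac12+\alpha_i),\\
\cZ(\alpha)=\prod_{i\le j}\zeta(1+\alpha_i+\alpha_j).
\end{gather*}
We use the notation $\cL$ for Dirichlet characters too. For primitive $\psi$, the functional equation says that $\Lambda(\alpha,\psi)=d^{\langle\alpha\rangle}\bG(\alpha)\cL(\alpha,\psi)$ is even in each $\alpha_i$. Given a prime $p$, put $x_i=p^{-1/2-\alpha_i}$. Let $\h_j$ be the coefficient of $t^j$ in $\prod_i(1-x_it)^{-1}$, and let $\cZ_p=\prod_{i\le j}(1-x_ix_j)^{-1}$. For an integer $D\ge0$ define $A_D(\alpha)=\prod_pA_{D,p}$, where
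\begin{equation}\label{eq:A}
\begin{split}
\cZ_pA_{D,p}={}&\frac12\sum_{j\ge0}\h_j^2+\frac{p-1}{2(p+1)}\prod_i(1-x_i^2)^{-1}\\
&+\frac{p-1}{p^2}\sum_{j\ge0}\h_{2j}+\one_{p\nmid D}\Big(\frac1{p(p+1)}-\frac1{p^4}\Big).
\end{split}
\end{equation}
If all $|\Re\alpha_i|\le a\le\frac18$, then $A_{D,p}=1+O(p^{-2+4a})$. Finally put $C(\alpha)=\frac1{2\pi}\bG(\alpha)\cZ(\alpha)A_D(\alpha)$.

\begin{thm}\label{thm:shift}
There are absolute constants $\delta,B>0$ with the following property. Fix $D\ge1$. Let $W$ be smooth and supported in $[\frac12,4]$, with Mellin transform $\widetilde W$, and put $\|W\|_B=\max_{j\le B}\sup|W^{(j)}|$. Then for $\alpha\in(i\mathbb R)^4$ and $X\ge2$,
\begin{equation}\label{eq:shift}
\begin{split}
\sum_{\substack{d\\(f,D)=1}}W\Big(\frac dX\Big)\sumstar_\psi\Lambda(\alpha,\psi)={}&\sum_{\omega\in\{\pm1\}^4}C(\omega\alpha)\widetilde W(\beta(\omega\alpha))X^{\beta(\omega\alpha)}\\
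&+O\big(|\bG(\alpha)|(1+|\alpha|)^B\|W\|_BX^{3/2-\delta}\big).
\end{split}
\end{equation}
Here $\omega\alpha=(\omega_i\alpha_i)_i$, and the main term is defined by continuity where its summands have poles.
\end{thm}

The main term is the one given by the recipe of \cite{CFKRS}. For fundamental discriminants the recipe predicts \eqref{eq:shift} with $D=0$. We do not prove that case, but positivity gives the predicted asymptotic as an upper bound.

\begin{cor}\label{cor}
As $X\to\infty$,
\[
\sum_{\substack{d\le X\\ -d\ \mathrm{fundamental}}}\ \sum_{\psi}L(\tfrac12,\psi)^4\le\Big(\frac{A_0(0)}{14515200\,\pi}+o(1)\Big)X^{3/2}(\log X)^{10}.
\]
\end{cor}

We describe the proof briefly. Orthogonality leads to a sum of the divisor function $\tau_4(n)$ over the solutions of $4n=b^2+dk^2$. We eliminate $d$ and read this equation as a congruence modulo $k^2$, a switch of divisors like that in the asymptotic large sieve of Conrey, Iwaniec and Soundararajan \cite{CIS}. This produces a mean of $L(\frac12+u,\chi)^4L(2s,\bar\chi^2)$ over characters modulo $k^2$. It contains main terms, so an upper bound is not enough. For a square modulus, however, the Gauss sum of $\chi^2$ is essentially the square of the Gauss sum of $\chi$. Applying the functional equation to just two of the four factors therefore removes all root numbers. (Dualizing one half of $\tau_4=\tau*\tau$ is also a step in Chandee and Li's bound for the eighth moment over $\Gamma_1(q)$ \cite{CL}.) What remains is a quadratic divisor problem. As in \cite{CIS}, a short vertical integral keeps its two variables of comparable size.

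None of the off-diagonal main terms is computed. We find only the power of $X$ that each one carries, and recover the coefficients from the diagonal by symmetry, much as residues of multiple Dirichlet series are found in \cite{DGH}. We have not tried to optimize $\delta$. To reach $D=0$ one would have to show that discriminants with a large square factor contribute little, and this remains open.

\section{Approximate functional equation and reduction to the main proposition}

Throughout, $B$ is a large absolute constant and $\epsilon>0$ is arbitrarily small. Neither need be the same at each occurrence. Implied constants may depend on $\epsilon$ and $D$, and $X$ is large. We begin with a bound for a single discriminant.

\begin{lem}\label{lem:single}
We have $\sum_\psi^*|L(\frac12+it,\psi)|^4\ll d^{1+\epsilon}(1+|t|)^3$.
\end{lem}

\begin{proof}
For trivial $\psi$ use the convexity bound. Otherwise let $N=(d(2+|t|)^2)^{1+\epsilon}$. The approximate functional equation \cite[Theorem 5.3]{IK} for $L(s,\psi)^2$ gives
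\[
|L(\tfrac12+it,\psi)|^2\ll1+\Big|\sum_{\mathrm N\mathfrak a\le N}a(\mathfrak a)\psi(\mathfrak a)\Big|,
\]
where $\mathfrak a$ runs over ideals of $\cO_d$ prime to $f$, and $a(\mathfrak a)\ll \mathrm N\mathfrak a^{-1/2+\epsilon}$ does not depend on $\psi$. Square and sum over all $\psi$. Only pairs with $\mathfrak a\bar{\mathfrak b}$ principal survive, so the result is
\[
\ll h(d)N^\epsilon\sum_{0<b^2+dk^2\le4N^2}(b^2+dk^2)^{-1/2}\ll h(d)d^{-1/2}N^{1+\epsilon}.\qedhere
\]
\end{proof}

We shall improve the resulting mean value by iteration, in the manner of Heath-Brown \cite{HB2}. Let $\mathrm H(\theta)$ be the statement that, for some constant $B_1$,
\[
\sum_{d\le X}\sumstar_\psi|L(\tfrac12+it,\psi)|^4\ll X^\theta(1+|t|)^{B_1}\qquad(X\ge1,\ t\in\mathbb R).
\]
Lemma \ref{lem:single} gives $\mathrm H(3)$. The same bound follows from $\mathrm H(\theta)$ at points $s_0$ with $\Re s_0=\frac12+\epsilon$. To see this, apply Cauchy's formula to $(s-1)^4e^{(s-s_0)^2}L(s,\psi)^4$ in the strip $\frac12\le\Re s\le2$.

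From now on $\alpha\in(i\mathbb R)^4$. Put $\|\alpha\|=2+|\alpha|+\max|\sum e_i\alpha_i|^{-1}$, the maximum being over nonzero $e\in\{0,\pm1\}^4$. We call $\alpha$ generic if $\|\alpha\|<\infty$. For generic $\alpha$ let
\[
G(z)=e^{z^2}\prod_{i\le j}\Big(1-\frac{4z^2}{(\alpha_i+\alpha_j)^2}\Big)\prod_{i,\pm}\Big(1-\frac{z^2}{(\frac12\pm\alpha_i)^2}\Big).
\]
As in \cite{Yo}, the zeros of $G$ serve to cancel unwanted poles. We write $\alpha+z$ for $(\alpha_i+z)_i$. Let $M(\alpha;W)$ be the left side of \eqref{eq:shift}.

\begin{lem}\label{lem:afe}
For generic $\alpha$ we have $M(\alpha;W)=I(\alpha)+I(-\alpha)$, where
\[
I(\alpha)=\frac1{2\pi i}\int_{(\epsilon)}\sum_{\substack{d\\(f,D)=1}}W\Big(\frac dX\Big)\sumstar_\psi\Lambda(\alpha+z,\psi)\,G(z)\frac{dz}z .
\]
\end{lem}

\begin{proof}
Move the line to $\Re z=-\epsilon$ and replace $z$ by $-z$. The function $G$ is even, and is the same for $\alpha$ and $-\alpha$.
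\end{proof}

The theorems will follow from the next proposition.

\begin{prop}\label{prop}
There is an absolute constant $\delta_0>0$ with the following property. Assume $\mathrm H(\theta)$, where $\theta\ge\frac32$. Let $\alpha$ be generic, and suppose that $\widetilde W(\beta(\omega\alpha))=0$ for the fourteen sign vectors $\omega\neq\pm(1,1,1,1)$. Then, for a constant $B_2$ depending only on $B_1$,
\[
I(\alpha)=C(\alpha)\widetilde W(\beta(\alpha))X^{\beta(\alpha)}+O\big(|\bG(\alpha)|\,\|\alpha\|^{B_2}\|W\|_{B_2}X^{\theta-3\delta_0}\big).
\]
\end{prop}

\begin{proof}[Deduction of Theorem \ref{thm:shift}]
Assume $\mathrm H(\theta)$, and first let $\alpha$ be generic. The sixteen points $\beta(\omega\alpha)$ are at least $\|\alpha\|^{-1}$ apart. Let $Q_\omega$ be their Lagrange interpolation polynomials, and put $W_\omega=Q_\omega(-x\frac d{dx})W$. Then $W=\sum_\omega W_\omega$ and $\widetilde W_\omega=Q_\omega\widetilde W$. By the functional equation, $M(\alpha;W_\omega)=M(\omega\alpha;W_\omega)$. Apply Lemma \ref{lem:afe}, and then the proposition to $\pm\omega\alpha$ and $W_\omega$. The only main term is $C(\omega\alpha)\widetilde W(\beta(\omega\alpha))X^{\beta(\omega\alpha)}$. Summing over $\omega$ gives \eqref{eq:shift} with an error term of the shape in the proposition.

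Next we remove the dependence on $\|\alpha\|$. The main term of \eqref{eq:shift} is meromorphic for $|\Re\alpha_i|<\frac18$ and invariant under signed permutations. Its only possible poles are simple poles along the mirrors $\alpha_i=0$ and $\alpha_i=\pm\alpha_j$, so by invariance it is holomorphic. Let $\alpha\in(i\mathbb R)^4$ be arbitrary and put $\alpha(\tau)=\alpha+i\tau(1,2,4,8)$. In the rest of this proof we omit factors $|\bG(\alpha)|(1+|\alpha|)^{O(1)}\|W\|_{O(1)}$. Use the maximum principle on a circle in the $\tau$-plane that avoids the poles of the summands. It shows that the main term is $O(X^{3/2+\epsilon})$ at $\tau=0$ and $O(X^5)$ for $|\tau|\le10^{-3}$. By the convexity bound, the error $E(\tau)$ in \eqref{eq:shift} at $\alpha(\tau)$ is also $O(X^5)$ in this disc. Hence, for fixed $n$ and small $\tau>0$,
\[
E(0)=\sum_{j=1}^n(-1)^{j-1}\binom njE(j\tau)+O(\tau^nX^5).
\]
No form $\sum e_i\alpha_i$ vanishes at $(1,2,4,8)$. So we can choose $\tau\asymp X^{-\delta_1}$ with $\|\alpha(j\tau)\|\ll X^{\delta_1}+|\alpha|$ for $1\le j\le n$. Taking $\delta_1$ small and then $n$ large, we obtain $E(0)\ll X^{\theta-2\delta_0}$.

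Now take $D=1$, $W\ge0$ and $\alpha=(it,it,-it,-it)$, and sum over dyadic ranges. We find that $\mathrm H(\theta)$ implies $\mathrm H(\max(\theta-2\delta_0,\frac32+\delta_0))$. After boundedly many steps we reach $\mathrm H(\frac32+\delta_0)$, and the theorem follows with $\delta=\delta_0$.
\end{proof}

\begin{proof}[Deduction of Theorem \ref{thm:main} and Corollary \ref{cor}]
At $\alpha=0$ the main term of \eqref{eq:shift} is $\bG(0)\int W(x/X)x^{1/2}Q(\log x)\,dx$, where
\[
Q(\log x)=\bG(0)^{-1}\lim_{\alpha\to0}\sum_\omega C(\omega\alpha)x^{\langle\omega\alpha\rangle}.
\]
This is the usual symplectic moment polynomial \cite{CFKRS}. It has degree $10$ and leading coefficient
\[
\frac{A_D(0)}{2\pi}\prod_{j=1}^4\frac{j!}{(2j)!}=\frac{A_D(0)}{2\pi\cdot4838400}>0.
\]
Since $L(\frac12,\psi)^4\ge0$, we may approximate $\one_{(1,2]}$ from above and below by functions $W$ with $\|W\|_B\ll X^{\delta/2}$. Summing dyadically gives, with a smaller $\delta$,
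\[
\sum_{\substack{d\le X\\(f,D)=1}}\sumstar_\psi L(\tfrac12,\psi)^4=\int_0^Xx^{1/2}Q(\log x)\,dx+O(X^{3/2-\delta}).
\]
For the corollary, discard the terms with $f>1$, take $D=n!$, and let $n\to\infty$ after $X\to\infty$. For the theorem take $D=1$. If $\psi$ is primitive and real, then $L(s,\psi)=L(s,\chi_1)L(s,\chi_2)$, where $\chi_1,\chi_2$ are real primitive characters whose conductors have product $d$. Heath-Brown \cite[Theorem 2]{HB2} showed that $\sum|L(\frac12,\chi)|^4\ll x^{1+\epsilon}$, the sum being over real primitive $\chi$ of conductor at most $x$. So the real $\psi$ contribute $O(X^{1+\epsilon})$, and the others count each $\varrho\in\mathcal F(X)$ twice.
\end{proof}

\section{Preliminary lemmas}

We need two standard estimates for Dirichlet $L$-functions. The first follows from \cite[Theorem 10.1]{Mo} and convexity. The second is Burgess's bound \cite[Theorem 12.9]{IK}.

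\begin{lem}\label{lem:known}
For $\frac12\le\sigma\le\frac34$ and $U\ge1$,
\[
\sum_{\chi\bmod q}\int_{-U}^U|L(\sigma+it,\chi)|^4\,dt\ll(qU)^{1+\epsilon}.
\]
Also $L(\frac12+it,\chi)\ll q^{3/16+\epsilon}(1+|t|)$ for every $\chi$ modulo $q$.
\end{lem}

The next lemma is a familiar use of zero density estimates; compare \cite{GS}.

\begin{lem}\label{lem:exc}
Let $\mathcal B(d_0)$ be the supremum of $|L(\sigma+it,\chi_{d_0})|/(1+|t|)$ over $\sigma\ge\frac{99}{100}$ and $t\in\mathbb R$. Then $\mathcal B(d_0)\ll d_0^{1/100+\epsilon}$. Moreover $\mathcal B(d_0)\ll d_0^\epsilon$ outside an exceptional set with $O(x^{1/4})$ elements up to $x$.
\end{lem}

\begin{proof}
The trivial bound $(d_0(1+|t|))^{1/100+\epsilon}$ proves the first claim, and disposes of $|t|>d_0$ in the second. Call $d_0$ exceptional if $L(s,\chi_{d_0})$ has a zero with $\sigma\ge\frac{49}{50}$ and $|t|\le2d_0$. For $\sigma\ge\frac45$ we have
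\[
\sum_{q\le x}\ \sumstar_{\chi\bmod q} N(\sigma,U,\chi)\ll(x^2U)^{2(1-\sigma)/\sigma+\epsilon}
\]
by \cite[Theorem 12.2]{Mo}, which gives the stated count. For the other $d_0$, the Borel--Carath\'eodory and three circles theorems give $\log L(s,\chi_{d_0})=o(\log d_0)$ for $\sigma\ge\frac{99}{100}$ and $|t|\le d_0$.
\end{proof}

For a primitive character $\chi$ modulo $q$, put $\g(\chi)=q^{-1/2}\sum_x\chi(x)e(x/q)$.

\begin{lem}\label{lem:gauss}
Let $\xi$ be primitive modulo $r$, and let $\xi^2$ be induced by the primitive character $\xi'$ modulo $r'$. Let $\kappa$ be squarefree and prime to $2r$, and let $\chi$ be primitive modulo $\kappa^2$. Then $\chi^2$ is primitive and
\[
\g(\bar\xi'\bar\chi^2)=\g(\bar\xi')\g(\xi)^2\,\chi(r^2)\bar\chi(4r'^2)\,\g(\xi\chi)^{-2}.
\]
\end{lem}

\begin{proof}
The character $\chi^2$ is primitive because $\kappa$ is odd. Hence $\kappa\,\g(\chi)^2/\g(\chi^2)$ is the Jacobi sum
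\[
\sum_x\chi(x(1-x))=\bar\chi(4)\sum_y\chi(1-y^2).
\]
The sum over $y$ in a class modulo $\kappa$ vanishes unless $\kappa\mid y$, so the Jacobi sum equals $\kappa\bar\chi(4)$. Thus $\g(\bar\chi^2)=\bar\chi(4)\g(\chi)^{-2}$. Now use the rule $\g(\chi_1\chi_2)=\chi_1(q_2)\chi_2(q_1)\g(\chi_1)\g(\chi_2)$, valid for coprime moduli $q_1,q_2$, on both sides.
\end{proof}

Fix a smooth function $\Omega$ on $(0,\infty)$ that vanishes on $[2,\infty)$ and satisfies $\Omega(x)+\Omega(1/x)=1$. Its Mellin transform $\widetilde\Omega$ is odd and decays rapidly in vertical strips. Its only pole is at $0$, and is simple with residue $1$. For a vector $\gamma$ of any length, define $\tau_\gamma$ by $\sum\tau_\gamma(n)n^{-s}=\prod_i\zeta(s+\gamma_i)$, and put
\[
\tau'=\tau_{(\alpha_1,\alpha_2)},\qquad\tau''=\tau_{(-\alpha_3,-\alpha_4)}.
\]
Put also $\lambda_1=2-\lambda_2=1-\alpha_1+\alpha_2$ and $\lambda_3=2-\lambda_4=1+\alpha_3-\alpha_4$. The following form of the quadratic divisor problem is of a well known type \cite{HB1,DFI1}. We include a proof because we need a character twist and polynomial dependence on the shifts.

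\begin{lem}\label{lem:div}
Let $a,b,\Delta$ be nonzero integers, let $\xi$ be a character modulo $r$, and let $P\ge\max(|a|,|b|,r,\|\alpha\|)$. Let $F$ be smooth and supported in $[P^{-1},P]^2$, with partial derivatives of order at most $B$ bounded by $1$. Then for $N\ge1$,
\begin{multline*}
\sum_{an_1-bn_2=\Delta}\xi(n_1)\bar\xi(n_2)\tau'(n_1)\tau''(n_2)F\Big(\frac{n_1}N,\frac{n_2}N\Big)\\
=\sum_{\substack{i=1,2\\j=3,4}}N^{1-\alpha_i+\alpha_j}\zeta(\lambda_i)\zeta(\lambda_j)\sum_{l_1,l_2\ge1}\frac{\mathfrak s(l_1,l_2)}{l_1^{\lambda_i}l_2^{\lambda_j}}\int F(x,y)x^{-\alpha_i}y^{\alpha_j}dx+O(P^BN^{3/4+\epsilon}),
\end{multline*}
where $y=(ax-\Delta/N)/b$. The number $\mathfrak s(l_1,l_2)$ is independent of $N$ and $F$, has modulus at most $l_1l_2$, and has period $rbl_2$ in $\Delta$. For $L\ge1$,
\begin{equation}\label{eq:stail}
\sum_{\max(l_1,l_2)\ge L}\frac{|\mathfrak s(l_1,l_2)|}{l_1l_2}\ll P^B|\Delta|^\epsilon L^{-1/2}.
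\end{equation}
\end{lem}

\begin{proof}
Let $c_l(n)$ be the Ramanujan sum and write $n_2=(an_1-\Delta)/b$. Define $\mathfrak s(l_1,l_2)$ as the mean value over $n_1\in\mathbb Z$ of
\[
\one_{n_2\in\mathbb Z}\,\xi(n_1)\bar\xi(n_2)c_{l_1}(n_1)c_{l_2}(n_2).
\]
Since $c_l$ is orthogonal to functions of period $q$ when $l\nmid q$, this mean vanishes unless $l_1\mid rbl_2$ and $l_2\mid ral_1$. We have $|c_l(n)|\le\sum_{e\mid(l,n)}e$. The conditions $e_1\mid n_1$ and $e_2\mid n_2$ force $(e_1,e_2)\mid\Delta$, and hold with density at most $|a|/[e_1,e_2]$. Therefore $\mathfrak s(l_1,l_2)\ll P(l_1l_2)^\epsilon(l_1,\Delta)$, and
\begin{equation}\label{eq:ssum}
\sum_{l_1,l_2}|\mathfrak s(l_1,l_2)|\,l_1^{-1}l_2^{-1/2}\ll P^B\sum_l(l,\Delta)l^{-3/2+\epsilon}\ll P^B|\Delta|^\epsilon.
\end{equation}
This implies \eqref{eq:stail}. We may assume $|\Delta|\le2P^2N$, as otherwise the sum and the main term vanish.

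For $(x,l)=1$, the Estermann function $\sum_n\tau'(n)e(nx/l)n^{-s}$ has simple poles at $s=1-\alpha_i$, $i=1,2$, with residues $\zeta(\lambda_i)l^{-\lambda_i}$. For $\Re s<0$ it equals
\[
l^{1-2s-\alpha_1-\alpha_2}\sum_\pm\Gamma_\pm(s)\sum_n\overline{\tau'(n)}\,e(\pm n\bar x/l)n^{s-1},
\]
where $\Gamma_\pm$ is independent of $x,l$ and has polynomial growth in $s$ and $\alpha$ \cite[Lemma 3.7]{Mot}. Detect a congruence by additive characters, move the Mellin integral to $\Re s=-\epsilon$, and use Weil's bound for the resulting Kloosterman sums. If $F_1$ is supported in $[P^{-1},P]$ and its first $B$ derivatives are $P^{O(1)}$, this gives
\begin{multline*}
\sum_{n\equiv n^*\ (q)}\tau'(n)F_1\Big(\frac nN\Big)=\sum_{i=1,2}\frac{\zeta(\lambda_i)N^{1-\alpha_i}}q\sum_{l\mid q}\frac{c_l(n^*)}{l^{\lambda_i}}\int F_1(x)x^{-\alpha_i}dx\\
+O\big(P^Bq^{1/2+\epsilon}(n^*,q)^{1/2}\big).
\end{multline*}
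Now insert the identity
\[
\tau''(n_2)=\sum_{j=3,4}n_2^{\alpha_j}\sum_{m\mid n_2}m^{1-\lambda_j}\Omega(m/\sqrt{n_2}).
\]
For each $m\le2\sqrt{PN}$, the variable $n_1$ lies in at most $r|a|$ classes $n^*$ modulo $q=r|b|m$, and $(n^*,q)\le r|b|(\Delta,m)$. So the error terms total $O(P^BN^{3/4+\epsilon})$. In the main terms write $\one_{m\mid n_2}=m^{-1}\sum_{l_2\mid m}c_{l_2}(n_2)$. We obtain the main term of the lemma, except that $\zeta(\lambda_j)l_2^{-\lambda_j}$ is replaced, inside the integral, by
\[
\sum_{l_2\mid m}\frac{\Omega(m/\sqrt{Ny})}{m^{\lambda_j}}=\frac{\zeta(\lambda_j)}{l_2^{\lambda_j}}+\frac{\widetilde\Omega(1-\lambda_j)(Ny)^{(1-\lambda_j)/2}}{l_2}+O\Big(\frac{P^B}{N^{1/4}l_2^{1/2}}\Big).
\]
This evaluation comes from moving a Mellin integral to $\Re s=-\frac12$. After multiplication by $(Ny)^{\alpha_j}$, the middle terms for $j=3$ and $j=4$ cancel, because $\widetilde\Omega$ is odd. The last term is acceptable by \eqref{eq:ssum}.
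\end{proof}

Finally we collect some facts about ideals; see \cite[\S7]{Cox} for background. Let $\nu_\psi(n)$ be the sum of $\psi(\mathfrak a)$ over the invertible integral ideals of $\cO_d$ of norm $n$ that are not divisible by any rational prime. Let $L_p(s,\psi)$ be the Euler factor of $L(s,\psi)$ at $p$. For $p\mid f$ put $\iota=p-\chi_{d/p^2}(p)$.

\begin{lem}\label{lem:ideals}
Let $d>4$. The function $\nu_\psi$ is multiplicative, and $|\nu_\psi(p^j)|\le2p^{j/2}$ for odd $p$. Moreover:
\begin{enumerate}
\item If $p\mid f$, then $1+\nu_\psi(p^2)=\iota\one_{p\mid c_\psi}$.
\item If $p\nmid c_\psi$, then $\sum_j\nu_\psi(p^j)p^{-js}=(1-p^{-2s})L_p(s,\psi)$.
\item Summing over all characters of $\cC_d$, we have
\[
\frac1{h(d)}\sum_\psi\nu_\psi(n)=\one_{n=1}+\#\{b\in\mathbb Z,\ k\ge1:\ 4n=b^2+dk^2,\ (n,k)=1\}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
View $\psi$ as an id\`ele class character trivial on the rational id\`eles. Invertible ideals are locally principal, which gives multiplicativity. The ideals counted by $\nu_\psi(n)$ correspond to distinct solutions $b$ modulo $2n$ of $b^2\equiv-d\pmod{4n}$, which gives the bound.

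Let $p\mid f$, and put $\cO=\cO_d\otimes\mathbb Z_p$ and $\cO'=\cO_{d/p^2}\otimes\mathbb Z_p$. Then $\cO=\mathbb Z_p+p\cO'$, the non-units of $\cO$ form the set $p\cO'$, and $[\cO'^\times:\cO^\times]=\iota$. Also $\psi$ is trivial on $\cO'^\times$ exactly when $p\mid c_\psi$. The ideals counted by $\nu_\psi(p^2)$ are locally $pu\cO$, where $u$ runs over the nontrivial classes of $\cO'^\times/\cO^\times$. This proves (1).

Part (2) says that the generating series of $\psi$ over all invertible integral ideals of $p$-power norm is $L_p(s,\psi)$. This is clear if $p\nmid f$. If $p\mid f$ and $p\nmid c_\psi$, then $L_p=1$. The generating series is also $1$, since $p\cO'$ is stable under $\cO'^\times$.

The left side of (3) counts the elements $\frac12(b+k\sqrt{-d})\in\cO_d$ of norm $n$, up to sign, that are divisible by no rational prime. The last condition is equivalent to $(n,k)=1$.
\end{proof}

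\section{First steps in the proof of Proposition \ref{prop}}

Assume the hypotheses of the proposition. We write $E\lle E'$ to mean
\[
E\ll X^\epsilon|\bG(\alpha)|\,\|\alpha\|^{B_2}\|W\|_{B_2}E'
\]
for a suitable $B_2$. Three parameters $2\le Y\le T\le J\le X$ will be chosen at the end. We put $\gamma=\alpha+z$, and now form $x_i$, $\h_j$ and $\cZ_p$ with $\gamma$ in place of $\alpha$.

\subsection*{Reduction to periodic weights}
Define
\[
g_p(j,d)=\begin{cases}
\frac p{p-1}\sum_{l\ge0}\h_l\h_{l+j}&\text{if }\chi_d(p)=1,\\
\frac p{p+1}\prod_i(1-x_i^2)^{-1}&\text{if }\chi_d(p)=-1,\ j=0,\\
\sum_{l\ge0}\h_{2l+j}&\text{if }p\mid d,\ p\nmid f,\ j\in\{0,1\},\\
\one_{j=0}-1/\iota&\text{if }p\mid f,\ p\nmid D,\ j\in\{0,2\},
\end{cases}
\]
and $g_p(j,d)=0$ otherwise. Let $\cL_p$ be the Euler factor of $\cL(\gamma,\psi)$. By direct expansion when $p\nmid f$, and by Lemma \ref{lem:ideals}(1) when $p\mid f$,
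\begin{equation}\label{eq:Ep}
E_p:=\sum_{j\ge0}g_p(j,d)\nu_\psi(p^j)=\one_{p\nmid c_\psi(f,D)}\Big(1-\frac{\chi_d(p)}p\Big)^{-1}\cL_p.
\end{equation}
We compare this with $E_p^0=\cZ_p\sum_j\h_j\nu_\psi(p^j)$, whose coefficients do not depend on $d$. For odd squarefree $m$ put
\[
\cL_m(\gamma,\psi)=E_2\prod_{p\mid m}(E_p-E_p^0)\prod_{p\nmid2m}E_p^0,
\]
\[
I_m=\frac1{2\pi i}\int_{(8)}\bG(\gamma)\sum_dW\Big(\frac dX\Big)\frac{d^{1/2+\langle\gamma\rangle}}{\pi h(d)}\sum_\psi\cL_m(\gamma,\psi)\,G(z)\frac{dz}z.
\]
Here $d$ runs over all positive integers congruent to $0$ or $3$ modulo $4$, and $\psi$ over all characters of $\cC_d$.

\begin{lem}\label{lem:trunc}
We have $I(\alpha)-\sum_m\Omega(m/Y)I_m\lle X^\theta Y^{-1/100}$.
\end{lem}

\begin{proof}
Let $\Re z\ge\epsilon$. For $p\nmid c_\psi$ write $L_p(s,\psi)=(1-a_pp^{-s}+\chi_d(p)p^{-2s})^{-1}$. Up to $O(p^{-3/2})$, Lemma \ref{lem:ideals}(2) gives
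\[
E_p^0=1+a_p\h_1+(a_p^2-\chi_d(p))\h_2,\qquad \cL_p=E_p^0+\chi_d(p)\sum_{i<j}x_ix_j.
\]
For odd $p\mid c_\psi$ we have $E_p^0\ll1$. Hence $\cL_m/\cL$ is holomorphic and bounded in $z$. The poles of $\cL$ for trivial $\psi$ are cancelled by $G$, so we may move the line in $I_m$ to $\Re z=\epsilon$. The same expansions and \eqref{eq:Ep} show that
\[
\sum_m\frac{\cL_m(\gamma,\psi)}{m^s}=\cL(\gamma,\psi)\,U(s)\,L(1+s,\chi_d)\prod_{i<j}\frac{L(1+s+\gamma_i+\gamma_j,\chi_d)}{L(1+\gamma_i+\gamma_j,\chi_d)}.
\]
Here $U$ is an Euler product that converges absolutely for $\Re s\ge-\frac1{100}$, where it is $O(d^\epsilon c_\psi^{1/100})$. By \eqref{eq:Ep}, $U(0)=\one_{c_\psi=(f,D)=1}$.

Write $\Omega(m/Y)$ as a Mellin integral and move it to $\Re s=-\frac1{100}$. Since $\pi h(d)=\sqrt d\,L(1,\chi_d)$, the residue at $s=0$ contributes exactly $I(\alpha)$. By Siegel's bound $h(d)\gg d^{1/2-\epsilon}$, it remains to show that
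\[
\sum_{d\le4X}\mathcal B(d_0)^7\sum_\psi c_\psi^{1/100}|\cL(\gamma,\psi)|\ll X^{\theta+\epsilon}(1+|\gamma|)^{B_2}.
\]
For non-exceptional $d_0$ in Lemma \ref{lem:exc}, apply $\mathrm H(\theta)$ with $4X/c^2$ in place of $X$ to the characters with $c_\psi=c$, and sum over $c$. For exceptional $d_0$ use Lemma \ref{lem:single}, which extends to the line $\frac12+\epsilon$ in the same way as $\mathrm H(\theta)$. Apart from a power of $1+|\gamma|$, these $d_0$ contribute
\[
\ll X^{1+\epsilon}\sum_{d_0\text{ exceptional}}(X/d_0)^{1/2}d_0^{7/100}\ll X^{3/2+\epsilon}.\qedhere
\]
\end{proof}

Fix an odd squarefree $m\le2Y$ and put $R=32m^3$. For odd $p$, the number $g_p(j,d)$ depends only on $d$ modulo $p^3$. The number $g_2(j,d)$ depends only on $d$ modulo $32$, and we set it equal to $0$ for $d\equiv1,2\pmod4$. For $n_0\mid R^\infty$ and any integer $d$ put
\[
\rho(n_0,d)=\cZ_2^{-1}g_2(\ord_2n_0,d)\prod_{p\mid m}\big(\cZ_p^{-1}g_p(\ord_pn_0,d)-\h_{\ord_pn_0}\big),
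\]
and let $\rho(n_0,d)=0$ if $d\notin\mathbb Z$. This function has period $R$ in $d$. It is holomorphic in $z$ for $-\frac18\le\Re z\le12$, and there
\begin{equation}\label{eq:rho}
\rho(n_0,d)\ll m^Bn_0^{-1/3-\Re z},\qquad \rho(n_0,a^2d)=\rho(n_0,d)\quad(d\in\mathbb Z,\ (a,R)=1).
\end{equation}
Write $n=n_0n_1$ with $n_0\mid R^\infty$ and $(n_1,R)=1$. On $\Re z=8$ we have
\[
\cL_m(\gamma,\psi)=\cZ(\gamma)\sum_n\rho(n_0,d)\frac{\tau_\gamma(n_1)}{\sqrt{n_1}}\nu_\psi(n).
\]
Put $K(z)=\bG(\gamma)\cZ(\gamma)G(z)/(\pi z)$. Its only pole in $\Re z>-\frac12$ is at $z=0$. We now apply Lemma \ref{lem:ideals}(3) to $I_m$.

\subsection*{The diagonal}
The term $\one_{n=1}$ contributes
\[
\frac1{2\pi i}\int_{(8)}K(z)\sum_d\rho(1,d)W(d/X)d^{1/2+\langle\gamma\rangle}dz .
\]
Move the line to $\Re z=-\frac18$, and in the residue sum over $d$ in classes modulo $R$. With an error $\lle m^BX^{5/4}$, we get
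\[
\pi^{-1}\bG(\alpha)\cZ(\alpha)\,\bar\rho_m\widetilde W(\beta(\alpha))X^{\beta(\alpha)},
\]
where $\bar\rho_m$ is the mean of $\rho(1,d)$ over all integers $d$, at $z=0$.

Among $d\equiv0,3\pmod 4$, each value $\chi_d(p)=\pm1$ has density $\frac{p-1}{2p}$, the case $p\mid d$, $p\nmid f$ has density $\frac{p-1}{p^2}$, and the case $p\mid f$ has density $p^{-2}$. In the last case the mean of $1/\iota$ is $\frac1{p+1}+\frac1{p^2}$. All this holds for $p=2$ as well. By \eqref{eq:A}, $\bar\rho_m=\frac12A_{D,2}\prod_{p\mid m}(A_{D,p}-1)$, and so
\[
\sum_m\Omega(m/Y)\bar\rho_m=\tfrac12A_D(\alpha)+O(Y^{-1/2}).
\]
Thus the diagonal gives the main term of Proposition \ref{prop}, with an error
\begin{equation}\label{eq:diag}
\lle X^{3/2}Y^{-1/2}+Y^BX^{5/4}.
\end{equation}

\subsection*{The dual family}
If $b=0$, then $k\le2$ and $n\asymp X$. On moving to $\Re z=\epsilon$ we see that these terms contribute $\lle m^BX^{7/6}$ to $I_m$. The remaining terms give
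\[
\cR=\frac2{2\pi i}\int_{(8)}K(z)\sum_{\substack{k,b,n\ge1\\(n,k)=1}}\rho(n_0,d)\frac{\tau_\gamma(n_1)}{\sqrt{n_1}}W\Big(\frac dX\Big)d^{1/2+\langle\gamma\rangle}dz,
\]
where $d$ now stands for $(4n-b^2)/k^2$. Put
\[
\Phi(v)=\widetilde W(v+\tfrac12+\langle\alpha\rangle)X^{v+1/2+\langle\alpha\rangle},\qquad \mathscr B(s,w)=\frac{\Gamma(s)\Gamma(1-w)}{\Gamma(s+1-w)}.
\]
The hypothesis on $W$ gives
\begin{equation}\label{eq:vanish}
\Phi(1-\alpha_i)=\Phi(1-\alpha_i-\alpha_j)=0\qquad(i\ne j).
\end{equation}
Let $w=v-2z$. By Mellin inversion and the beta integral,
\[
W\Big(\frac dX\Big)d^{1/2+\langle\gamma\rangle}=\frac1{(2\pi i)^2}\int_{(10)}\int_{(1)}\Phi(v)\mathscr B(s,w)k^{2w}(4n)^{s-w}b^{-2s}\,ds\,dv,
\]
both sides being $0$ when $d\le0$.

Next we expand $\rho(n_0,d)$ in characters modulo $q=Rk^2$. Write $b=b_0b_1$ with $b_0=(b,R)$. Factor $q=q'q''$ into coprime parts, where $q''$ is composed of the primes that divide $R$ but not $R/b_0$. If $k^2\mid4n-b^2$ and $(n,k)=1$, then no odd prime divides $(b,k)$, and $4\mid b$ implies $4\nmid k$. Hence we may assume that $(b_1,q')=1$ and $q''\mid b_0^2$. Conversely, $(b_1,q')=1$ implies $(b_0b_1,R)=b_0$. For units $x$ modulo $q$ put
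\[
\phi(x)=\rho\Big(n_0,\frac{4n_0x-b_0^2}{k^2}\Big),\qquad\hat\phi(\chi)=\frac1{\varphi(q)}\sum_x\phi(x)\bar\chi(x).
\]
If $a$ is a unit modulo $q$ with $a\equiv b_1\pmod{q'}$, then $b^2\equiv a^2b_0^2\pmod q$. So \eqref{eq:rho} gives $\rho(n_0,d)=\phi(n_1\bar a^2)$. The same argument shows that $\phi(xa^2)=\phi(x)$ for units $a\equiv1\pmod{q'}$. Thus $\hat\phi(\chi)=0$ unless $\chi^2$ is induced from a character modulo $q'$, and $L(s,\bar\chi^2)$ will denote the $L$-function to that modulus.

We can now sum over $n_1$ and $b_1$. Replace $z$ by the variable $u=v-z-s$, so that
\[
z=v-u-s,\qquad w=2u+2s-v.
\]
We arrive at the absolutely convergent expression
\begin{multline}\label{eq:dual}
\cR=\frac2{(2\pi i)^3}\int_{(10)}\int_{(1)}\int_{(1)}K(z)\Phi(v)\mathscr B(s,w)\sum_{k\ge1}k^{2w}\sum_{n_0,b_0}\frac{(4n_0)^{s-w}}{b_0^{2s}}\\
\times\sum_{\chi\bmod q}\hat\phi(\chi)\cL(\alpha+u,\chi)L(2s,\bar\chi^2)\,du\,ds\,dv,
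\end{multline}
where $n_0\mid R^\infty$, $(n_0,k)=1$, $b_0\mid R$ and $q''\mid b_0^2$. The function $\phi$ is supported on at most $4R$ classes, so
\begin{equation}\label{eq:phihat}
n_0^{s-w}\hat\phi(\chi)\ll m^Bk^{-2+\epsilon}n_0^{-1/3-\Re u}.
\end{equation}
For $\Re u\ge0$ the sums over $n_0$ and $b_0$ therefore cost only a factor $m^B$. In vertical strips and away from poles, Stirling's formula gives
\begin{equation}\label{eq:beta}
\mathscr B(s,w)\ll(1+|w|)^B(1+|s|)^{\Re w-1}.
\end{equation}
Powers of $|w|$ and $|u+s|$ are harmless, because $K(z)\Phi(v)$ decays rapidly. For the same reason, once $u$ or $s$ has been fixed by taking a residue, the remaining integrals converge rapidly.

Keeping $\Re v=10$, move $u$ to $\Re u=0$, and then move $s$ to $\Re s=-\frac32$. The convexity bound justifies both steps. We obtain
\[
\cR=\cR_1+\cR_2+\cR_3.
\]
Here $\cR_1$ comes from the poles at $u=\frac12-\alpha_i$, for principal $\chi$. Since $\chi^2$ is even, $\Gamma(s)L(2s,\bar\chi^2)$ can have poles only at $s=\frac12$ and $s=0$, and only for real $\chi$. These poles give $\cR_2$. The integral on the new lines is $\cR_3$. We shall prove the following bounds.

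\begin{lem}\label{lem:R}
We have $\cR_1,\cR_2\lle Y^BX^{23/16}$ and
\[
\cR_3\lle X^{3/2}\big(Y^BT^{-1/4}+T^BJ^{-1/3}+J^BX^{-1/8}\big).
\]
\end{lem}

Sum these over $m\le2Y$, and add the errors from Lemma \ref{lem:trunc}, from \eqref{eq:diag} and from $b=0$. With $J=X^c$, $T=J^c$ and $Y=T^c$ for a small absolute constant $c>0$, we obtain Proposition \ref{prop}.

\section{Bounding $\cR_1$}

Consider the residue at $u=\frac12-\alpha_i$. For principal $\chi$, the residue of $\cL(\alpha+u,\chi)$ there is
\begin{equation}\label{eq:res}
\prod_{l\ne i}\zeta(1-\alpha_i+\alpha_l)\prod_{p\mid q}\prod_{l=1}^4(1-p^{-1+\alpha_i-\alpha_l}).
\end{equation}
Move $s$ from $\Re s=1$ to $\Re s=\frac18$, crossing a pole at $s=\frac12$. On the new line move $v$ to $\Re v=\frac78$. Then $\Re z=\frac14$ and $\Re w=\frac38$, so no pole is crossed, and the sum over $k$ converges absolutely by \eqref{eq:phihat}. This part is $\lle m^BX^{11/8}$.

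At $s=\frac12$ we have $v=z+1-\alpha_i$ and $w=1-\gamma_i$. Apart from the zeta values in \eqref{eq:res} and a constant, this residue is
\begin{equation}\label{eq:double}
\int_{(9)}K(z)\Phi(z+1-\alpha_i)\frac{4^{\gamma_i}\Gamma(\gamma_i)}{\Gamma(\frac12+\gamma_i)}\sum_{k\ge1}\frac{\mathfrak c(k)}{k^{2\gamma_i}}\,dz,
\end{equation}
where, with $\chi_0$ the principal character,
\[
\mathfrak c(k)=k^2\prod_{p\mid q}\prod_{l}(1-p^{-1+\alpha_i-\alpha_l})\sum_{n_0,b_0}\frac{n_0^{\gamma_i-1/2}}{b_0}\frac{\varphi(q')}{q'}\hat\phi(\chi_0).
\]
The function $\rho$ is a product of local factors, each invariant under squares of units. By the Chinese remainder theorem, $\mathfrak c(k)=\prod_p\mathfrak c_p(\ord_pk)$. For $p\nmid R$ we have $\mathfrak c_p(0)=1$ and
\[
\mathfrak c_p(j)=\prod_{l=1}^4(1-p^{-1+\alpha_i-\alpha_l})\qquad(j\ge1).
\]
For $p\mid R$, the factor $\mathfrak c_p(j)$ is holomorphic and $O(p^B)$ in $-\frac18\le\Re z\le9$. It is independent of $j$ for $j\ge2$. Indeed, in that case only $p\nmid n_0$ and $\ord_pb_0=\ord_p2$ contribute, and the integral values of $(4n_0x-b_0^2)/k^2$ are equidistributed modulo the $p$-part of $R$.

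It follows that the sum over $k$ in \eqref{eq:double} is $\zeta(2\gamma_i)$ times an Euler product. The factors at $p\mid R$ are polynomials in $p^{-2\gamma_i}$ of degree at most $2$. For $\Re z\ge-\frac18$ the other factors are
\[
1-\sum_{l=1}^4p^{-1-\gamma_i-\gamma_l}+O(p^{-7/4}).
\]
Therefore
\[
\cZ(\gamma)\sum_k\frac{\mathfrak c(k)}{k^{2\gamma_i}}=U_1(z)\,\zeta(2\gamma_i)\prod_{\substack{j\le l\\ j,l\neq i}}\zeta(1+\gamma_j+\gamma_l),
\]
with $U_1$ holomorphic and $O(m^B)$ for $-\frac18\le\Re z\le9$. The poles of these zeta functions, and the pole of $\Gamma(\gamma_i)$ at $z=-\alpha_i$, are cancelled by $G$. The pole at $z=0$ is cancelled by \eqref{eq:vanish}. Moving the line in \eqref{eq:double} to $\Re z=-\frac18$, we conclude that $\cR_1\lle m^BX^{11/8}$.

\section{Bounding $\cR_2$}

Here $\Re u=0$ and $s\in\{0,\frac12\}$. There are $O(q^\epsilon)$ real characters modulo $q$, and for each of them Lemma \ref{lem:known} gives
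\[
\cL(\alpha+u,\chi)\ll q^{3/4+\epsilon}(1+|\alpha|+|u|)^4 .
\]
A real character modulo $q$ is induced from one modulo $8mk$, so we may replace $q$ by $8mk$ in this bound. Move $v$ to $\Re v=\frac{15}{16}$. Then $\Re z\ge\frac7{16}$ and $\Re w\le\frac1{16}$, so no pole is crossed. By \eqref{eq:phihat}, the sum over $k$ is dominated by $\sum_kk^{1/8-2+3/4+\epsilon}$, which converges. Thus $\cR_2\lle m^BX^{23/16}$.

\section{Bounding $\cR_3$}

We use the following description of a twisted fourth moment, which is proved in Section \ref{sec:last}.

\begin{lem}\label{lem:dual}
Let $\xi$ be primitive modulo $r$, let $e_1,e_2$ be nonzero integers, and let $P\ge\max(r,|e_1|,|e_2|,\|\alpha\|)$ and $J\ge2$. Let $H$ be holomorphic for $|\Re u|\le1$, with $\|H\|=\sup|H(u)|e^{|u|/P}<\infty$. For squarefree $\kappa$ prime to $2re_1e_2$ put
\[
\mathcal N(\kappa)=\frac1{\varphi(\kappa^2)}\sumstar_{\chi\bmod\kappa^2}\frac{\chi(e_1)\bar\chi(e_2)}{\g(\xi\chi)^{2}}\int_{(0)}\kappa^{4u}\cL(\alpha+u,\xi\chi)H(u)\,du.
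\]
Then, up to an error
\begin{equation}\label{eq:Nerr}
O\big(\|H\|P^B\kappa^\epsilon(J^{-1/3}+J^B\kappa^{-1/3})\big),
\end{equation}
$\mathcal N(\kappa)$ is a sum of $O((PJ)^B)$ terms $\mathfrak l(H)\,\mathfrak b(\kappa)\,\kappa^{-2\alpha_i-2\alpha_j}$ with $i\ne j$. In each term, $\mathfrak l$ is a linear functional of norm $O((PJ)^B)$ that is independent of $\kappa$. The function $\mathfrak b$ is independent of $H$, is bounded by $1$, and has period $O((PJ)^B)$.
\end{lem}

\subsection*{Truncation}
Use $v$, $u=it$ and $y=u+s$ as variables, so that $\Re y=-\frac32$, $z=v-y$ and $w=2y-v$. If the primitive character $\eta$ modulo $Q$ induces $\chi^2$, then
\begin{multline}\label{eq:fe}
\Gamma(s)L(2s,\bar\chi^2)\\
=\g(\bar\eta)\Big(\frac Q\pi\Big)^{1/2-2s}\Gamma(\tfrac12-s)\prod_{p\mid q'}\Big(1-\frac{\bar\eta(p)}{p^{2s}}\Big)\sum_{h\ge1}\frac{\eta(h)}{h^{1-2s}}.
\end{multline}
In particular $L(2s,\bar\chi^2)\ll(q(1+|s|))^{7/2}$. Move $v$ to $\Re v=1+\epsilon$. By \eqref{eq:phihat} and \eqref{eq:beta}, the terms with given $k,n_0,b_0,\chi,h$ contribute
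\begin{equation}\label{eq:triv}
\lle \frac{m^BX^{3/2}}{n_0^{1/3}h^4k^{3+\epsilon}}\int_{-\infty}^\infty\frac{|\cL(\alpha+it,\chi)|}{(1+|t|)^{3/2}}\,dt.
\end{equation}
By H\"older's inequality and Lemma \ref{lem:known}, applied with a smaller $\epsilon$, the sum of \eqref{eq:triv} over all these variables converges. This justifies the move.

Given $k$ and $\chi$, let $\kappa$ be the product of the primes $p\nmid R$ such that $p\,\|\,k$ and $p^2$ divides the conductor of $\chi$. Write $k=\ell\kappa$ and $\chi=\xi_0\chi_1$, where $\xi_0$ has modulus $R\ell^2$ and $\chi_1$ is primitive modulo $\kappa^2$. Let $\ell_1$ be the product of the primes $p\nmid R$ with $p\,\|\,\ell$. Then $\chi$ is a character modulo $q/\ell_1$, so Lemma \ref{lem:known} saves a factor $\ell_1$. We have $\sum_\ell\ell^{-3/4}\ell_1^{-1}\ll m^\epsilon$ and $\sum_{n_0}n_0^{-1/12}\ll m^\epsilon$. Hence the terms with $\max(\ell,n_0,h)>T$ contribute
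\[
\lle m^BX^{3/2}T^{-1/4}.
\]
At the same cost we may insert the factor $e^{(u/T)^2}=1+O(\min(1,t^2/T^2))$.

\subsection*{The sum over $\kappa$}
Fix $\ell,n_0,h\le T$, and fix $b_0$ and $\xi_0$. Then $\kappa$ runs over all squarefree integers prime to $R\ell h$, and $\chi_1$ over all primitive characters modulo $\kappa^2$. Let $\phi_\ell$ be the function $\phi$ for $k=\ell$. By \eqref{eq:rho}, $\phi(x)$ is $\phi_\ell(x)$ times the indicator of $4n_0x\equiv b_0^2\pmod{\kappa^2}$. Therefore
\[
\hat\phi(\chi)=\hat\phi_\ell(\xi_0)\frac{\chi_1(4n_0)\bar\chi_1(b_0^2)}{\varphi(\kappa^2)}.
\]
Let $\xi$ be the primitive character inducing $\xi_0$. In \eqref{eq:fe} we have $\eta=\xi'\chi_1^2$ and $Q=r'\kappa^2$, and Lemma \ref{lem:gauss} expresses $\g(\bar\eta)$ through $\g(\xi\chi_1)^{-2}$. Write $\cL(\alpha+u,\chi)$ as $\cL(\alpha+u,\xi\chi_1)$ times a finite product over $p\mid R\ell$. Multiply out this product and the one in \eqref{eq:fe}. The total power of $\kappa$ is $\kappa^{2w+1-4s}=\kappa^{1-2v+4u}$. What remains of $\cR_3$ is thus a sum of $O(T^B)$ expressions
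\begin{equation}\label{eq:piece}
\int_{(-3/2)}\int_{(1+\epsilon)}K(v-y)\Phi(v)\sum_{(\kappa,R\ell h)=1}\mu^2(\kappa)\kappa^{1-2v}\mathcal N(\kappa)\,dv\,dy.
\end{equation}
In each of them, $r,e_1,e_2\ll T^B$ are composed of primes dividing $R\ell h$, and
\[
H(u)=c(v,y)\,U^ue^{(u/T)^2}\frac{\Gamma(1-w)\Gamma(\frac12-y+u)}{\Gamma(y-u+1-w)}.
\]
Here $U>0$ is a constant with $U^{\pm1}\ll T^B$, and $c(v,y)\ll T^B$ is holomorphic in $v$ for $\frac34\le\Re v\le2$. For such $v$, Lemma \ref{lem:dual} applies with $P=T^B\|\alpha\|$ and $\|H\|\ll T^B(1+|v|+|y|)^B$. Its main terms and its error term are holomorphic in $v$, being bounded linear functionals of $H$.

Consider a main term, and absorb the condition $(\kappa,R\ell h)=1$ into $\mathfrak b$. Writing $\mu^2(\kappa)=\sum_{a^2\mid\kappa}\mu(a)$, we find that
\[
\sum_{\kappa\le x}\mu^2(\kappa)\mathfrak b(\kappa)=c_{\mathfrak b}x+O((PJ)^Bx^{1/2}),\qquad|c_{\mathfrak b}|\le1.
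\]
So the series $\sum_\kappa\mu^2(\kappa)\mathfrak b(\kappa)\kappa^{1-2v-2\alpha_i-2\alpha_j}$ continues to $\Re v>\frac34$ with polynomial growth. Its only possible pole is a simple one at $v=1-\alpha_i-\alpha_j$, which is cancelled by \eqref{eq:vanish}. Moving to $\Re v=\frac78$, we see that the main terms contribute $\lle J^BX^{11/8}$ to \eqref{eq:piece}.

For the error term, move to $\Re v=\frac34$ when $\kappa\le\sqrt X$, and to $\Re v=2$ otherwise. By \eqref{eq:Nerr} its contribution is
\begin{multline*}
\lle T^BX^{1/2}\sum_\kappa\kappa^{1+\epsilon}\min\Big\{\Big(\frac X{\kappa^2}\Big)^{3/4},\Big(\frac X{\kappa^2}\Big)^2\Big\}\big(J^{-1/3}+J^B\kappa^{-1/3}\big)\\
\ll T^BX^{3/2+\epsilon}\big(J^{-1/3}+J^BX^{-1/6}\big).
\end{multline*}
This proves Lemma \ref{lem:R}, subject to Lemma \ref{lem:dual}.

\section{Proof of Lemma \ref{lem:dual}}\label{sec:last}

We may assume $\|H\|=1$. We may also assume $\kappa>1$, since for $\kappa=1$ the error term absorbs everything.

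\subsection*{Removing the root number}
Let $\eta=\xi\chi$ have parity $\mathfrak a\in\{0,1\}$, and put
\[
\Gamma_{\mathfrak a}(s)=(r/\pi)^{s/2}\Gamma\big(\tfrac14+\tfrac{s+\mathfrak a}2\big),\qquad \Xi(s,\eta)=\kappa^s\Gamma_{\mathfrak a}(s)L(\tfrac12+s,\eta).
\]
Then $\Xi(s,\eta)=i^{-\mathfrak a}\g(\eta)\Xi(-s,\bar\eta)$. Applying this to two of the four factors gives
\[
\g(\eta)^{-2}\kappa^{4u}\cL(\alpha+u,\eta)=\frac{(-1)^{\mathfrak a}\kappa^{-2\langle\alpha\rangle}F(0)}{\prod_i\Gamma_{\mathfrak a}(u+\alpha_i)},
\]
where
\[
F(z)=\prod_{i=1,2}\Xi(z+u+\alpha_i,\eta)\prod_{j=3,4}\Xi(z-u-\alpha_j,\bar\eta).
\]
The function $F$ is entire, and $F(-z)$ is $F(z)$ with the pairs $(\alpha_1,\alpha_2)$ and $(\alpha_3,\alpha_4)$ exchanged. We have $F(0)=\frac1{2\pi i}\int_{(1)}(F(z)+F(-z))G_1(z)\frac{dz}z$, where
\[
G_1(z)=e^{z^2}\prod_{i\ne j}\Big(1-\frac{4z^2}{(\alpha_i-\alpha_j)^2}\Big)\Big(1-\frac{4z^2}{(1+\alpha_i-\alpha_j)^2}\Big).
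\]
By symmetry it suffices to treat $F(z)$. We detect the parity by $\frac12(1+(-1)^{\mathfrak a}\eta(-1))$, which at most changes the sign of $e_1$. Also
\[
\sumstar_{\chi\bmod\kappa^2}=\sum_{\kappa_1\mid\kappa}\mu(\kappa_1)\sum_{\chi\bmod\kappa^2/\kappa_1}.
\]
So we must consider $\kappa^{-2\alpha_3-2\alpha_4}\sum_{\kappa_1\mid\kappa}\mu(\kappa_1)S(\kappa_1)$, where
\[
S(\kappa_1)=\sum_{\chi\bmod\kappa^2/\kappa_1}\frac{\chi(e_1)\bar\chi(e_2)}{\varphi(\kappa^2)}\sum_{n_1,n_2}\frac{\xi\chi(n_1)\overline{\xi\chi}(n_2)\tau'(n_1)\tau''(n_2)}{\sqrt{n_1n_2}}V\Big(\frac{n_1}{\kappa^2},\frac{n_2}{\kappa^2}\Big)
\]
and
\begin{multline*}
V(x,y)=\frac1{2\pi i}\int_{(0)}\int_{(1)}\frac{\prod_{i=1,2}\Gamma_{\mathfrak a}(z+u+\alpha_i)\prod_{j=3,4}\Gamma_{\mathfrak a}(z-u-\alpha_j)}{\prod_{i=1}^4\Gamma_{\mathfrak a}(u+\alpha_i)}\\
\times x^{-z-u}y^{-z+u}H(u)G_1(z)\frac{dz}z\,du.
\end{multline*}
The function $V$ is linear in $H$ and does not depend on $\kappa$. Each of $\Re(z+u)$ and $\Re(z-u)$ may be moved independently to $\epsilon$ or to $2$. For derivatives of bounded order this gives
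\begin{equation}\label{eq:V}
x^ay^bV^{(a,b)}(x,y)\ll P^B\min(x^{-\epsilon},x^{-2})\min(y^{-\epsilon},y^{-2}).
\end{equation}

\subsection*{Case 1: $\kappa_1>J$}
Insert the definition of $V$, so that the sums over $n_1,n_2$ become four $L$-functions, and move both $z+u$ and $z-u$ to real part $\epsilon$. By Lemma \ref{lem:known}, the new integral is $O(P^B\kappa^\epsilon/\kappa_1)$. Poles occur only when $\xi\chi$ is principal, at $z+u=\frac12-\alpha_i$ and $z-u=\frac12+\alpha_j$. The double residues vanish because of $G_1$, and the single residues give $O(P^B\kappa^{-1+\epsilon})$. All this is within \eqref{eq:Nerr}.

\subsection*{Case 2: $\kappa_1\le J$}
By orthogonality, and M\"obius inversion of the condition $(n_1,\kappa)=1$,
\[
S(\kappa_1)=\frac1{\kappa_1}\sum_{g\mid\kappa}\mu(g)\sum_{\substack{e_1n_1\equiv e_2n_2\ (\kappa^2/\kappa_1)\\ g\mid n_1}}\frac{\xi(n_1)\bar\xi(n_2)\tau'(n_1)\tau''(n_2)}{\sqrt{n_1n_2}}V\Big(\frac{n_1}{\kappa^2},\frac{n_2}{\kappa^2}\Big).
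\]
Here $g\mid n_2$ as well. For a given $g$, the diagonal terms $e_1n_1=e_2n_2$ contribute $O(P^B\kappa^\epsilon/g)$. Off-diagonal terms with $n_1\asymp N_1$ and $n_2\asymp N_2$ exist only if $P\max(N_1,N_2)\gg\kappa^2/\kappa_1$. Choosing the smaller variable first, we see that their number is $O(P\kappa_1N_1N_2/(g\kappa^2))$. By \eqref{eq:V} we may therefore discard all $g>J$, and in the off-diagonal terms we may cut $V$ off smoothly to $[1/J,J]^2$. The cost is $O(P^B\kappa^\epsilon J^{-1/3})$.

For $g\le J$ we use the Hecke relation
\[
\tau'(gn)=\sum_{g_1\mid(g,n)}\mu(g_1)g_1^{-\alpha_1-\alpha_2}\tau'(g/g_1)\tau'(n/g_1).
\]
This leaves at most $J^3$ sums
\begin{equation}\label{eq:final}
\sum_{an_1\equiv bn_2\ (\kappa^2/\kappa_1)}\frac{\xi(n_1)\bar\xi(n_2)\tau'(n_1)\tau''(n_2)}{\sqrt{n_1n_2}}V\Big(\frac{gg_1n_1}{\kappa^2},\frac{n_2}{\kappa^2}\Big),
\end{equation}
with $a=e_1gg_1$ and $b=e_2$, and with the cutoff understood off the diagonal. Each is multiplied by a bounded coefficient independent of $\kappa$, and by the periodic function $\one_{[\kappa_1,g]\mid\kappa}$.

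The diagonal of \eqref{eq:final} is empty unless $ab>0$. In that case $n_1=b'n$ and $n_2=a'n$, where $a'/b'$ is $a/b$ in lowest terms with $a',b'>0$. The series
\[
\sum_{(n,r)=1}\tau'(b'n)\tau''(a'n)n^{-1-2z}
\]
equals $\prod_{i=1,2}\prod_{j=3,4}\zeta(1+2z+\alpha_i-\alpha_j)$ times an Euler product that is holomorphic and $O((PJ)^B)$ for $\Re z\ge-\frac18$. The poles are cancelled by $G_1$. The only dependence on $\kappa$ is through $\kappa^{4z}$. Moving to $\Re z=-\frac18$, we find that the diagonal is a constant $\mathfrak l(H)$ plus $O((PJ)^B\kappa^{-1/2})$. With the outer factor $\kappa^{-2\alpha_3-2\alpha_4}$, this has the required form.

Off the diagonal we have $an_1-bn_2=\Delta$, where $\Delta=t\kappa^2/\kappa_1$ and $0<|t|\ll(PJ)^B$. For each $t$ apply Lemma \ref{lem:div} with $N=\kappa^2$ and with $(PJ)^B$ in place of $P$. The errors total $O((PJ)^B\kappa^{-1/2+\epsilon})$. Since $\Delta/N=t/\kappa_1$, the integrals in the main terms do not depend on $\kappa$. By \eqref{eq:stail}, we may restrict $l_1$ and $l_2$ to be at most a fixed large power of $PJ$, at the cost $O(\kappa^\epsilon/J)$. Each remaining function $\one_{[\kappa_1,g]\mid\kappa}\,\mathfrak s(l_1,l_2)$ is periodic in $\kappa$, with size and period $O((PJ)^B)$. It is multiplied by
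\[
\kappa^{-2\alpha_3-2\alpha_4}\kappa^{-2\alpha_i+2\alpha_j}=\kappa^{-2\alpha_i-2\alpha_{7-j}}\qquad(i\in\{1,2\},\ j\in\{3,4\}).
\]
These terms also have the required form. This proves Lemma \ref{lem:dual}, and with it Proposition \ref{prop}. \qed

\end{document}
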